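\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\bt}{\mathbf t}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{The KP hierarchy on the positive Sato Grassmannian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Totally non-negative (tnn) points of Grassmannians and flag varieties give regular solutions of the KP and full Kostant-Toda hierarchies. We show that these solutions and their limits are all the regular solutions with bounded spectrum. We first prove estimates for tnn solitons which do not depend on the size of the Grassmannian, including a sharp bound on the amplitude and a sharp zero-free region for the $\tau$-function. They imply that the solitons with spectral parameters in a fixed interval form a relatively compact family. We then show that its closure consists exactly of the real solutions with spectrum in that interval whose $\tau$-function vanishes at no real time. This extends Marchenko's theory of reflectionless potentials from KdV to KP. In particular, after a Galilean boost, every real regular solution in the Segal-Wilson class, and every real regular finite-gap solution, is a limit of tnn solitons. We prove an analogous result for the doubly infinite full Kostant-Toda hierarchy.
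\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The KP equation, proposed by Kadomtsev and Petviashvili in 1970 and used to model waves on shallow water, is
\[
(-4u_t+6uu_x+u_{xxx})_x+3u_{yy}=0 .
\]
It belongs to a hierarchy of commuting flows with times $\bt=(t_1,t_2,\dots)$, where $(t_1,t_2,t_3)=(x,y,t)$. We record the times in the polynomial $\theta(\kappa)=\sum_j t_j\kappa^j$. By the theory of Sato \cite{Sato}, solutions have the form $u=2\partial_x^2\log\tau$, where the \emph{$\tau$-function} is attached to a point of an infinite-dimensional Grassmannian. The simplest examples are the \emph{solitons}
\begin{equation}\label{eq:soliton}
\tau_A(\theta)=\sum_{J}\Delta_J(A)\prod_{i<j\in J}(\kappa_j-\kappa_i)\,\prod_{j\in J}e^{\theta(\kappa_j)} .
\end{equation}
Here $\kappa_1<\dots<\kappa_n$ are real, $A$ is a real $k\times n$ matrix of rank $k$, and $\Delta_J(A)$ is its maximal minor in the column set $J$.

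A solution blows up where $\tau$ vanishes. The basic problem about real solutions is therefore to find those which are \emph{regular}, that is, whose $\tau$-function has no zero at real times. Two families are well understood. Kodama and Williams \cite{KW13,KW14} showed that the regular solitons are those for which $A$ is \emph{totally non-negative} (tnn). In \cite{KW15} they used the same mechanism to attach a complete flow of the \emph{full Kostant-Toda} (f-KT) hierarchy to each point of the tnn flag variety; see also \cite{KS,Xie}. The second family consists of the real regular finite-gap solutions, which Dubrovin and Natanzon \cite{DN} identified with data on M-curves. Abenda and Grinevich \cite{AG} obtained totally positive solitons by degenerating such curves.

Each of these solutions depends on finitely many parameters. It is natural to ask whether total positivity also governs regularity in infinite dimensions, and what happens to tnn solitons when $k$ and $n$ grow. The latter is the existence problem for a soliton gas \cite{El}. For the KdV equation the answers are classical. Lundina \cite{Lundina} and Marchenko \cite{Marchenko} proved that solitons with bounded spectrum form a relatively compact family and described its closure (see also \cite{GKZ}), and Kotani \cite{Kotani08,Kotani18} related this closure to the non-vanishing of $\tau$-functions. These works rest on the spectral theory of the self-adjoint Schr\"odinger operator. For KP it is replaced by a heat operator, and to our knowledge no corresponding results were known.

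Our first main result, Theorem \ref{thm:bounds}, gives estimates for tnn solitons which are independent of $k$, $n$ and $A$. Two of them are sharp:
\[
0\le u\le \tfrac12(\kappa_n-\kappa_1)^2\ \text{ at real times},\qquad
\tau_A\neq0\ \text{ for }\ |\im x|<\frac{\pi}{\kappa_n-\kappa_1}
\]
when the other times are real. The third is a Gaussian bound for $\tau_A$. It implies that every sequence of tnn solitons with parameters in a fixed interval $I$ has a subsequence converging to a bounded, real-analytic, global solution.

Our second main result, Theorem \ref{thm:main}, identifies all the limits. We say that a solution has \emph{spectrum in $I$} if its two-point function continues holomorphically to the complement of $I$. This is the class of Segal and Wilson \cite{SW}, with their disc replaced by an interval. We prove that
\begin{center}
\emph{a real solution is a limit of tnn solitons with parameters in $I$\\ if and only if it has spectrum in $I$ and is regular.}
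\end{center}
Both conditions are also equivalent to a bound on numbers of zeros, which plays the role of total non-negativity in the Sato Grassmannian.

Finally, we deduce that every real regular Segal-Wilson solution is a limit of tnn solitons after a Galilean boost (Corollary \ref{cor:SW}). This includes all real regular finite-gap solutions (Corollary \ref{cor:gap}), and so reverses the direction of \cite{AG}. We also show that the flows of \cite{KW15} are dense among the complete flows of the doubly infinite f-KT hierarchy with spectrum in an interval (Theorem \ref{thm:fKT}). Throughout, as in \cite{KW15}, regularity refers to all the times of the hierarchy.

The paper is organized as follows. Sections \ref{sec:sol} and \ref{sec:Sato} recall solitons and the Sato Grassmannian, and derive the bound on zeros from regularity. Section \ref{sec:bounds} contains the uniform estimates. In Section \ref{sec:closure} we construct the approximating solitons, and in Section \ref{sec:appl} we give the applications.

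\section{The tnn Grassmannian and its solitons}\label{sec:sol}

In this section we fix notation for solitons and attach a probability measure to each tnn soliton.

\subsection{Sign changes}
A real $k\times n$ matrix $A$ of rank $k$ is \emph{tnn} if $\Delta_J(A)\geq0$ for all $J$. Zeros are ignored when we count the sign changes of a vector.

\begin{lemma}\label{lem:GK}
If $A$ is tnn, each vector in its row span has at most $k-1$ sign changes. A nonzero real vector $(y_i)$ with $\sum_i y_i\kappa_i^l=0$ for $0\le l<k$ has at least $k$ sign changes.
\end{lemma}

The first statement is due to Gantmacher and Krein \cite{GK}. For the second, a vector with fewer sign changes would have a positive pairing with a polynomial of degree less than $k$.

\subsection{Positive solitons}
By the Binet-Cauchy formula, \eqref{eq:soliton} equals
\begin{equation}\label{eq:det}
\tau_A(\theta)=\det\Big(\sum_{i=1}^n A_{ri}\,\kappa_i^{\,l}\,e^{\theta(\kappa_i)}\Big)_{1\le r\le k,\ 0\le l<k}.
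\end{equation}
Let $I=[a,b]$. We call $\tau_A$ a \emph{positive soliton on $I$} if $A$ is tnn and all the $\kappa_i$ lie in $I$. We allow $\theta$ to be any complex function on $I$.

For a positive soliton, the terms of $\tau_A(0)$, divided by their sum, form a probability measure on the $k$-subsets $J$. Writing $\E$ for its expectation, we have
\[
\frac{\tau_A(\theta)}{\tau_A(0)}=\E\,e^{X(\theta)},\qquad\text{where}\quad X(\theta)=\sum_{j\in J}\theta(\kappa_j).
\]

\begin{remark}\label{rem:tilt}
If $\theta_0$ is real, then $\tau_A(\theta_0+\theta)=\tau_{A'}(\theta)$, where $A'$ is obtained by multiplying the $i$th column of $A$ by $e^{\theta_0(\kappa_i)}$. The matrix $A'$ is again tnn. Hence the second derivative of $\log\tau_A$ at $\theta_0$ in a real direction $\theta$ is $\Var X(\theta)$ for the measure of $A'$. In particular, $u=2\Var X(\kappa)$ for this measure.
\end{remark}

\subsection{The full Kostant-Toda hierarchy}\label{sec:fKT}
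This is the system
\[
\partial L/\partial t_j=[(L^j)_{\ge0},L],
\]
where $L=(a_{i,j})$ has ones on the superdiagonal and zeros above it. In \cite[Sections 4 and 5]{KW15}, a solution with eigenvalues $\kappa_1,\dots,\kappa_n$ is attached to each point of the tnn flag variety. Its $k$th $\tau$-function $\tau_k$ is a positive multiple of $\tau_{A_k}$, where $A_k$ represents the $k$-dimensional member of the flag. The matrix $L$ comes from an LU-factorization, and is holomorphic wherever no $\tau_k$ vanishes. One has $a_{k,k}=\partial_x\log(\tau_k/\tau_{k-1})$, and summing the equations for the diagonal entries gives $a_{k+1,k}=\partial_x^2\log\tau_k$.

\section{The Sato Grassmannian and its positive part}\label{sec:Sato}

In this section we recall Sato's description of all formal solutions. We then define the positive part of his Grassmannian and show that it contains every regular solution.

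\subsection{Planes and $\tau$-functions}
A \emph{plane} is a real subspace $W\subset\R((z^{-1}))$ with a basis of the form
\[
w_\alpha=z^\alpha+\sum_{\beta\ge0}K_{\alpha\beta}z^{-\beta-1},\qquad \alpha=0,1,2,\dots .
\]
The planes form the big cell of the real Sato Grassmannian. A sequence of planes \emph{converges} if each coefficient $K_{\alpha\beta}$ does. The \emph{degree} of a nonzero element of $W$ is its highest exponent. We put
\[
K(z,z')=\sum_{\alpha,\beta}K_{\alpha\beta}\,z^{-\beta-1}z'^{-\alpha-1},\qquad
\tau_W=\sum_{\lambda}\det\big((-1)^{\beta_j+1}K_{\alpha_i\beta_j}\big)\,s_\lambda(\bt).
\]
Here $\lambda=(\alpha_1,\dots,\alpha_m\,|\,\beta_1,\dots,\beta_m)$ runs over all partitions in Frobenius notation, and $s_\lambda$ is the Schur function with $p_j=jt_j$. Let $\ell_z(\kappa)=\log(1-\kappa/z)$. We use the following standard facts about formal series.

\begin{theorem}\cite{Sato,SW,HB}\label{thm:Sato}
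\begin{enumerate}
\item The series $\tau_W$ are the real formal solutions of the Hirota equations of the KP hierarchy with constant term $1$. If $t_j$ has weight $j$, the lowest weight part of any nonzero formal solution is a multiple of a single Schur function.
\item There is a unique series $\psi=e^{\theta(z)}(1+\chi_1z^{-1}+\cdots)$ whose Taylor coefficients in $\bt$ lie in $W$. It satisfies $u_W:=2\partial_x^2\log\tau_W=-2\partial_x\chi_1$.
\item We have
\begin{gather}
\tau_W(\ell_z-\ell_{z'})=1+(z'-z)K(z,z'),\label{eq:two}\\
\det\big(w_j(z_i)\big)_{0\le i,j\le d}=\tau_W(\ell_{z_0}+\dots+\ell_{z_d})\prod_{i<j}(z_j-z_i).\label{eq:interp}
\end{gather}
\item Multiplying $W$ by a real series $G=1+O(z^{-1})$ multiplies $\tau_W$ by $e^{\Lambda(\theta)}$, where $\Lambda$ is the linear form with $e^{\Lambda(\ell_z)}=G(z)$.
\item Let $\eta_1,\dots,\eta_k$ be linear forms on $\R[z]$ with $\det(\eta_r(z^l))_{0\le l<k}\neq0$. Then $z^{-k}\bigcap_r\ker\eta_r$ is a plane, and its $\tau$-function is a constant multiple of $\det(\eta_r(z^le^{\theta(z)}))$.
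\end{enumerate}
\end{theorem}

The operation in (4) is called a \emph{gauge transformation}, and it does not change $u_W$. Each plane has a unique gauge transform whose $\tau$-function has no linear term. We call this transform \emph{normalized}; it depends continuously on the plane. By (5) and \eqref{eq:det}, each positive soliton has a plane.

\subsection{Planes with bounded spectrum}
Let $\Omega$ be either a compact interval containing $0$ or a closed disc centered at $0$, and let $D=\widehat\C\setminus\Omega$.

\begin{definition}
A plane has \emph{spectrum in $\Omega$} if $K$ converges near $(\infty,\infty)$ and extends holomorphically to $D\times D$.
\end{definition}

A plane in the big cell of the Segal-Wilson Grassmannian of the circle $|z|=R$ is the graph of a bounded operator, so it has spectrum in the disc $|z|\le R$. If $W$ has spectrum in $\Omega$ and $P$ is a polynomial, then the element of $W$ with polynomial part $P$ is
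\begin{equation}\label{eq:element}
P(z)+\frac1{2\pi i}\oint K(z,z')P(z')\,dz',
\end{equation}
where the contour is any curve going once around $\Omega$. Thus the elements of $W$ are holomorphic on $\C\setminus\Omega$.

\begin{lemma}\label{lem:Fredholm}
If $W$ has spectrum in $\Omega$, then $\tau_W$ is the Taylor series of a function defined for all $\theta$ holomorphic near $\Omega$. This function is continuous under uniform convergence near $\Omega$, and holomorphic in any holomorphic family of $\theta$.
\end{lemma}

\begin{proof}
By \cite[I.3, Examples 9 and 14]{Mac}, we have $s_\lambda=\det(s_{(\alpha_i|\beta_j)})$ and
\[
B(z,z'):=\frac{e^{\theta(z')-\theta(z)}-1}{z-z'}=\sum_{\alpha,\beta}(-1)^{\beta+1}s_{(\alpha|\beta)}(\bt)\,z^\beta z'^{\alpha}.
\]
The Binet-Cauchy formula therefore gives
\[
\tau_W=\sum_{m\ge0}\frac1{m!^2}\oint\!\cdots\!\oint\det\big(K(z_i,z_j')\big)\det\big(B(z_i,z_j')\big)\prod_{i=1}^m\frac{dz_i\,dz_i'}{(2\pi i)^2}.
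\]
The contours can be shrunk to any curve around $\Omega$. By Hadamard's inequality the $m$th term is at most $(Cm)^m/m!^2$, with $C$ uniform when $\theta$ is bounded near $\Omega$.
\end{proof}

By analytic continuation, \eqref{eq:two} and \eqref{eq:interp} now hold for all points of $\C\setminus\Omega$.

\subsection{Regular planes are positive}

\begin{definition}
Let $W$ have spectrum in $\Omega$. We call $W$ \emph{regular} if $\tau_W(\theta)\neq0$ for every real polynomial $\theta$. We call $W$ \emph{positive} if each nonzero $w\in W$ has at most $\deg w$ zeros in $\C\setminus\Omega$, counted with multiplicity.
\end{definition}

For a soliton, positivity says that a polynomial orthogonal to the rows of $A$ has at least $k$ zeros in $\Omega$. So it is an analogue of the sign conditions of Lemma \ref{lem:GK}.

\begin{proposition}\label{prop:regpos}
A regular plane is positive.
\end{proposition}

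\begin{proof}
Let $\theta_0$ be holomorphic near $\Omega$ and real on the real axis. We first show that $\tau_W(\theta_0)>0$. By Runge's theorem $\theta_0$ is a limit of real polynomials, so $F(\bt)=\tau_W(\theta_0+\sum t_j\kappa^j)$ is a limit of translates of $\tau_W$. Hence $F$ solves the Hirota equations and is non-negative at real times. It is not identically zero, since $-\theta_0$ is also a limit of polynomials.

Suppose that $F(0)=0$. Then the lowest weight part of $F$ is a nonzero multiple of some $s_\lambda$ with $\lambda\neq\emptyset$, and this $s_\lambda$ cannot change sign. But let $h$ be the largest hook length of $\lambda$. By the Murnaghan-Nakayama rule, $s_\lambda$ has degree exactly one in $t_h$, so it does change sign. Thus $\tau_W(\theta_0)>0$.

Now suppose that $w\in W$ has more than $\deg w$ zeros in $\C\setminus\Omega$. Choose zeros $z_0,\dots,z_d$, listed with multiplicity and invariant under conjugation, with $d\ge\deg w$. Since $w$ is a combination of $w_0,\dots,w_d$, formula \eqref{eq:interp} (in its confluent form if zeros are repeated) gives $\tau_W(\ell_{z_0}+\dots+\ell_{z_d})=0$. The argument of $\tau_W$ here is real on the real axis, which contradicts the first part.
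\end{proof}

\section{Uniform estimates for positive solitons}\label{sec:bounds}

In this section we fix $I=[a,b]$ and write $\|\theta\|$ for the norm of $C^2(I)$. The normalized $\tau$-function of a positive soliton is
\[
\hat\tau_A(\theta)=\E\,e^{X(\theta)-\E X(\theta)}.
\]
The main result of this section is the following.

\begin{theorem}\label{thm:bounds}
There is a constant $C$, depending only on $I$, such that every positive soliton on $I$ has the following properties.
\begin{enumerate}
\item At all real times, $0\le u\le\frac12(b-a)^2$.
\item If the total variation of $\im\theta$ on $I$ is less than $\pi$, then $\tau_A(\theta)\ne0$.
\item We have $|\hat\tau_A(\theta)|\le e^{C\|\theta\|^2}$ for all $\theta\in C^2(I)$, and $\hat\tau_A(\theta)\ge1$ for real $\theta$.
\end{enumerate}
\end{theorem}

To prove it we use a function $m(z)$ which takes the place of the Weyl function in \cite{Marchenko}. Let $\Pi(z)=\prod_{j\in J}(z-\kappa_j)$.

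\begin{lemma}\label{lem:Weyl}
Let $p(z)=\E\,\Pi(z)$. The zeros of $p$ lie in $I$, and
\begin{equation}\label{eq:Weyl}
\frac{\E[\Pi(z)\Pi(z')]}{p(z)p(z')}=\frac{m(z)-m(z')}{z-z'}
\end{equation}
for a function $m(z)=z+c+\sum_l c_l/(\xi_l-z)$ with $c\in\R$, $c_l>0$ and $\xi_l\in I$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:interp} to the plane of the soliton. The case $d=0$ gives $w_0=z^{-k}p$. Write $w_1=z^{-k}q$, where $q$ is a monic polynomial of degree $k+1$. The case $d=1$ gives
\[
q(z)p(z')-p(z)q(z')=(z-z')\,\E[\Pi(z)\Pi(z')].
\]
This is \eqref{eq:Weyl} with $m=q/p$. Taking $z'=\bar z$ shows that $\im(q\bar p)>0$ on the upper half-plane. So $p$ has only real zeros, and $m$ maps the upper half-plane to itself. For real $z\notin I$, the sign of $\Pi(z)$ is independent of $J$, so $p(z)\neq0$. A real rational function with these properties has the stated form.
\end{proof}

\begin{lemma}\label{lem:var}
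For $z_0\notin\R$, the sum $Y=\sum_{j\in J}(z_0-\kappa_j)^{-1}$ satisfies
\[
\E|Y-\E Y|^2\le\frac1{4(\im z_0)^2}.
\]
\end{lemma}

\begin{proof}
We may assume $\im z_0>0$. Multiply the $i$th column of $A$ by $|z_0-\kappa_i|^{-2}$, and apply Lemma \ref{lem:Weyl} to the resulting positive soliton, with $z'=\bar z$. In terms of the original expectation, and the new $p$ and $m$, this gives
\[
\log\E\Big|\frac{\Pi(z)}{\Pi(z_0)}\Big|^2=\text{const}+\log|p(z)|^2+\log\im m(z)-\log\im z .
\]
Apply $\partial_z\partial_{\bar z}$ at $z_0$. The left side gives $\E|Y|^2-|\E Y|^2$. The right side gives
\[
\frac1{4(\im z_0)^2}-\frac{|m'(z_0)|^2}{4(\im m(z_0))^2}. \qedhere
\]
\end{proof}

We now prove Theorem \ref{thm:bounds}.

\begin{proof}
(1) By Remark \ref{rem:tilt} it suffices to bound $\Var X(\kappa)$. The right side of \eqref{eq:Weyl} is
\[
1+\sum_l\frac{c_l}{(z-\xi_l)(z'-\xi_l)}.
\]
Comparing the coefficients of $1/(zz')$ at infinity gives $\Var X(\kappa)=\sum_l c_l$. For real $z'<a$ and $z>b$, the left side of \eqref{eq:Weyl} is positive. Therefore
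\[
1>\sum_l\frac{c_l}{(z-\xi_l)(\xi_l-z')}\ge\frac{4}{(z-z')^2}\sum_lc_l .
\]
Letting $z\to b$ and $z'\to a$ gives $\Var X(\kappa)\le(b-a)^2/4$.

(2) Suppose that $\tau_A(\theta)=0$. By \eqref{eq:det} there is a nonzero vector $(x_i)$ in the complex row span of $A$ such that $y_i=x_ie^{\theta(\kappa_i)}$ satisfies $\sum_iy_i\kappa_i^l=0$ for $l<k$. Delete the indices with $x_i=0$. Let $S(x)$ be the sum of the angles, taken in $[0,\pi]$, between consecutive entries of $x$. By Crofton's formula, $S(x)/\pi$ is the average over $\phi$ of the number of sign changes of $\re(e^{i\phi}x)$. Lemma \ref{lem:GK} gives $S(x)\le(k-1)\pi$ and $S(y)\ge k\pi$. By the triangle inequality, $S(y)-S(x)$ is at most the total variation of $\im\theta$. This variation is thus at least $\pi$.

(3) Let $\theta$ be real. Extend it to a $C^2$ function on $\R$ of comparable norm, supported in a fixed compact set. As in the Helffer-Sj\"ostrand formula, put $\tilde\theta(s+iv)=(\theta(s)+iv\theta'(s))\chi(v)$, where $\chi$ is a fixed cutoff equal to $1$ near $0$. Then $|\bar\partial\tilde\theta(z)|\le C_1\|\theta\|\,|\im z|$, and
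\[
\theta(\kappa)=\frac1\pi\int_\C\frac{\bar\partial\tilde\theta(z)}{\kappa-z}\,d^2z .
\]
Lemma \ref{lem:var} and Minkowski's inequality give $\Var X(\theta)\le2C\|\theta\|^2$, with $C$ depending only on $I$. By Remark \ref{rem:tilt}, the second derivative of $s\mapsto\log\hat\tau_A(s\theta)$ lies between $0$ and $2C\|\theta\|^2$ for all real $s$. This function and its first derivative vanish at $0$, which proves (3) for real $\theta$. For complex $\theta$ we use $|\hat\tau_A(\theta)|\le\hat\tau_A(\re\theta)$.
\end{proof}

\begin{example}
Let $\tau_A=e^{\theta(a)}+e^{\theta(b)}$. Then $u$ attains the value $\frac12(b-a)^2$, and $\tau_A$ vanishes when $\theta(b)-\theta(a)=i\pi$. So (1) and (2) are sharp.
\end{example}

\begin{remark}
A related link between total positivity and zero-free regions is Purbhoo's theorem \cite{Purbhoo} that $\sum_J\Delta_J(A)\prod_{j\in J}z_j$ is stable when $A$ is tnn.
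\end{remark}

\begin{corollary}\label{cor:compact}
Every sequence of positive solitons on $I$, with arbitrary $k$ and $n$, has a subsequence along which $\hat\tau_A$ converges uniformly on compact subsets of $C^2(I)$. The limit $\tau$ is holomorphic and satisfies the three estimates of Theorem \ref{thm:bounds}. The solitons converge to $2\partial_x^2\log\tau$ with all derivatives, uniformly on compact sets of finitely many real times.
\end{corollary}

\begin{proof}
By (3) and Cauchy's estimates, the functions $\hat\tau_A$ are equicontinuous on bounded subsets of the separable space $C^2(I)$. The Arzel\`a-Ascoli theorem gives the subsequence, and derivatives converge by holomorphy. Since $\hat\tau_A\ge1$ at real times, the logarithms converge too. Estimates (1) and (3) pass to the limit directly. For (2), apply Hurwitz's theorem to $s\mapsto\tau(\re\theta+s\im\theta)$ on a strip containing $\R$ and $i$.
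\end{proof}

In view of Section \ref{sec:fKT}, we also obtain estimates for the flows of \cite{KW15} which are uniform in $n$.

\begin{corollary}
For an f-KT flow on the tnn flag variety, $0\le a_{k+1,k}\le\frac14(\kappa_n-\kappa_1)^2$ at all real times. When the other times are real, $L$ is holomorphic in the strip $|\im t_1|<\pi/(\kappa_n-\kappa_1)$.
\end{corollary}

\section{The closure of the set of positive solitons}\label{sec:closure}

In this section we take $I=[-2,2]$, which can be arranged by an affine change of $\kappa$. We call a plane a \emph{soliton limit} if it is a limit of gauge transforms of planes of positive solitons on $I$.

\begin{theorem}\label{thm:main}
For a plane $W$ the following are equivalent.
\begin{enumerate}
\item $W$ is a soliton limit.
\item Some gauge transform of $W$ has spectrum in $I$ and is regular.
\item Some gauge transform of $W$ has spectrum in $I$ and is positive.
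\end{enumerate}
In this case the solitons in (1) converge to $u_W$ with all derivatives, uniformly on compact sets, and the normalized $\tau$-function of $W$ satisfies the three estimates of Theorem \ref{thm:bounds}.
\end{theorem}

The main step is the construction of solitons from a positive plane, which we carry out first.

\subsection{From the interval to the circle}
Put $z=\zeta+\zeta^{-1}$. This identifies $|\zeta|>1$ with $\C\setminus I$, and $\R((z^{-1}))$ with $\R((\zeta^{-1}))$. Planes, degrees and convergence are the same in both variables. We write the basis of $W$ adapted to $\zeta$ as
\[
v_j=\zeta^j+\sum_{i\ge1}M_{ij}\zeta^{-i},\qquad j\ge0 .
\]
Having spectrum in the unit disc with respect to $\zeta$ means that
\begin{equation}\label{eq:growth}
\text{for each }\rho>1\text{ there is }C_\rho\text{ with }|M_{ij}|\le C_\rho\,\rho^{i+j}.
\end{equation}

\begin{lemma}\label{lem:growth}
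A plane with spectrum in $I$ satisfies \eqref{eq:growth}.
\end{lemma}

\begin{proof}
The element $v_j$ is given by \eqref{eq:element}, where $P(z)=\zeta^j+\zeta^{-j}$ if $j\geq1$ and $P=1$ if $j=0$. Take the image of the circle of radius $\rho$ as the contour. Then $|v_j-\zeta^j|\le C_\rho\rho^j$ on $|\zeta|=\rho$, and Cauchy's estimate applies.
\end{proof}

\begin{proposition}\label{prop:approx}
Suppose that $W$ satisfies \eqref{eq:growth}, and that each nonzero $w\in W$ has at most $\deg w$ zeros in $|\zeta|>1$. Then $W$ is a soliton limit.
\end{proposition}

For $r>1$, the dilated plane $\{w(r\zeta):w\in W\}$ has coefficients $r^{-i-j}M_{ij}$ and inherits the bound on zeros. It tends to $W$ as $r\to1$, and soliton limits form a closed set. So in the proof we may, and do, assume that
\begin{equation}\label{eq:decay}
|M_{ij}|\le C\sigma^{i+j}\qquad\text{for some }\sigma<1 .
\end{equation}

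\subsection{A tnn space attached to a positive plane}
For a real sequence $h=(h_j)_{j\ge0}\in\ell^2$, put $(Mh)_i=\sum_jM_{ij}h_j$ and
\[
v_h(\zeta)=\sum_{j\ge0}h_j\zeta^j+\sum_{i\ge1}(Mh)_i\zeta^{-i}.
\]
If $h$ has finite support, then $v_h\in W$. Fix a large integer $N$ and define
\[
\Phi h=\zeta^Nv_h(\zeta)+\zeta^{-N}v_h(\zeta^{-1}).
\]
This is modelled on Szeg\H{o}'s relation between orthogonal polynomials on the circle and on the interval \cite[Section 11.5]{Szego}. For $\zeta=e^{is}$ we have $\Phi h=2\re(e^{iNs}v_h)$. This is a real even function of $s$, which we also regard as a function of $z=2\cos s\in I$. Writing $[\varphi]_l$ for the coefficient of $\zeta^l$, we have
\begin{align}
[\Phi h]_{N+j}&=h_j+(Mh)_{2N+j}&&(j\ge0),\label{eq:high}\\
[\Phi h]_{l}&=(Mh)_{N-l}+(Mh)_{N+l}&&(0\le l<N).\label{eq:low}
\end{align}

\begin{lemma}\label{lem:codim}
For large $N$ there are real continuous functions $f_0,\dots,f_{N-1}$ on $[0,\pi]$ such that the image of $\Phi$ in $L^2[0,\pi]$ is the common kernel of the forms $\eta_r(\varphi)=\int_0^\pi\varphi f_r\,ds$.
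\end{lemma}

\begin{proof}
Write the right side of \eqref{eq:high} as $((1+T)h)_j$. By \eqref{eq:decay} we have $\|T\|=O(\sigma^{2N})$, so $1+T$ is invertible for large $N$. Given $\varphi$, let $h=(1+T)^{-1}([\varphi]_{N+j})_{j\ge0}$ and set $\eta_r(\varphi)=[\varphi-\Phi h]_r$ for $0\le r<N$. These forms all vanish exactly when $\varphi$ is in the image of $\Phi$.

The $j$th column of $M(1+T)^{-1}=M-M(1+T)^{-1}T$ has norm $O(\sigma^j)$. By \eqref{eq:low}, $\eta_r$ is therefore integration against a cosine series with exponentially decreasing coefficients.
\end{proof}

\begin{lemma}\label{lem:nonvanish}
For every real polynomial $\theta$,
\[
\mathcal D(\theta):=\det\big(\eta_r(z^le^{\theta(z)})\big)_{0\le r,l<N}\neq0 .
\]
\end{lemma}

\begin{proof}
Otherwise there is a nonzero real polynomial $P$ of degree less than $N$ such that $\varphi=Pe^\theta$ equals $\Phi h$ for some $h\neq0$. Since $\varphi$ is entire in $z$, \eqref{eq:high} and \eqref{eq:decay} give $h_j=O(\sigma^j)$. Truncating $h$, we obtain nonzero elements $v^{(n)}\in W$ which converge to $v_h$ uniformly on an annulus around the unit circle. Choose $\rho_n\downarrow1$ so that $v^{(n)}$ has no zero on $|\zeta|=\rho_n$.

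The winding number of $v^{(n)}$ along this circle is its degree minus the number of its zeros outside the circle. By hypothesis this is non-negative. The function $e^{iNs}v^{(n)}(\rho_ne^{is})$ is real at $s=0$ and $s=\pi$, and by conjugation symmetry its argument increases by at least $N\pi$ in between. Its real part therefore has at least $N$ zeros in $(0,\pi)$. In other words,
\[
\varphi_n=\zeta^Nv^{(n)}(\rho_n\zeta)+\zeta^{-N}v^{(n)}(\rho_n\zeta^{-1})
\]
has at least $N$ zeros in $I$. The $\varphi_n$ are holomorphic functions of $z$, and they converge to $\varphi$ uniformly in a neighborhood of $I$. By Hurwitz's theorem, $\varphi$ has at least $N$ zeros in $I$, counted with multiplicity. This is impossible, since $\deg P<N$.
\end{proof}

We now prove Proposition \ref{prop:approx}.

\begin{proof}
By Lemma \ref{lem:nonvanish}, $\mathcal D$ has constant sign. Changing the sign of $f_0$ if necessary, we may assume $\mathcal D>0$. Take points $s_1,\dots,s_N\in(0,\pi)$ with $\kappa_i=2\cos s_i$ increasing. By the Weierstrass theorem, the measure $\sum_i\delta_{s_i}$ is a weak limit of measures $e^{\theta(2\cos s)}ds$ with $\theta$ a real polynomial. Hence
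\[
\det\big(f_r(s_i)\big)\prod_{i<j}(\kappa_j-\kappa_i)\ge0,\qquad\text{so that}\qquad\det\big(f_r(s_i)\big)\ge0 .
\]

Now let $s_1>\dots>s_n$ be the midpoints of $n$ equal subintervals of $[0,\pi]$. Put $\kappa_i=2\cos s_i$ and $A_{ri}=\frac\pi nf_r(s_i)$. All maximal minors of $A$ are non-negative. The entries in \eqref{eq:det} are Riemann sums, so $\tau_A\to\mathcal D$ locally uniformly as $n\to\infty$. In particular $A$ has rank $N$ for large $n$, and so is tnn. By Theorem \ref{thm:Sato}(5), the plane
\[
W_N=z^{-N}\{\varphi\in\R[z]:\ \eta_0(\varphi)=\dots=\eta_{N-1}(\varphi)=0\}
\]
is a soliton limit.

It remains to show that the gauge transforms $(z/\zeta)^NW_N$ tend to $W$. Fix $j$, let $e_j$ be the $j$th unit vector of $\ell^2$, and let $h=(1+T)^{-1}e_j$. By \eqref{eq:high}, $\Phi h$ is a polynomial in $z$ of degree $N+j$, and $\zeta^{-N}\Phi h=\zeta^j+O(\zeta^{-1})$. This is the $j$th basis vector of $(z/\zeta)^NW_N$ adapted to $\zeta$. By \eqref{eq:low}, for $1\le i\le N$ its coefficient of $\zeta^{-i}$ is
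\[
(Mh)_i+(Mh)_{2N-i}.
\]
As $N\to\infty$ we have $h\to e_j$, and this coefficient tends to $M_{ij}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Proposition \ref{prop:regpos} shows that (2) implies (3). Lemma \ref{lem:growth} and Proposition \ref{prop:approx} show that (3) implies (1).

Assume (1). We may take $W$ and the approximating planes to be normalized. Then the Taylor coefficients of the functions $\hat\tau_A$ converge to those of $\tau_W$. By Corollary \ref{cor:compact}, a subsequence converges to a holomorphic function $\tau$ on $C^2(I)$ with Taylor series $\tau_W$. Polynomials are dense in $C^2(I)$, so $\tau$ does not depend on the subsequence, and the whole sequence converges. This proves the last assertion of the theorem.

The map $z\mapsto\ell_z$ is holomorphic from $\widehat\C\setminus I$ to $C^2(I)$. So $\tau(\ell_z-\ell_{z'})$ is holomorphic on $(\widehat\C\setminus I)^2$, and it equals $1$ on the diagonal. By \eqref{eq:two}, $W$ has spectrum in $I$. Finally, $\tau\ge1$ at real times, so $W$ is regular. \qed

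\begin{example}
Let $W=\R[\zeta]$, so that $M=0$. Then $f_r$ is a multiple of $\cos rs$, and $\mathcal D$ is a multiple of the Hankel determinant of the weight $e^{\theta(\kappa)}(4-\kappa^2)^{-1/2}$. The limit is the constant solution $u=2$, as the proof of Corollary \ref{cor:SW} below shows.
\end{example}

\section{Finite-gap solutions and the infinite f-KT hierarchy}\label{sec:appl}

In this section we apply the construction of Section \ref{sec:closure} to planes with spectrum in a disc, and to flags of planes.

\subsection{Segal-Wilson solutions}
The KP equation is invariant under the \emph{Galilean boosts} $u\mapsto 2c+u(x+3ct,y,t)$. Some boost is needed below, since positive solitons are non-negative while $u$ may be a negative constant.

\begin{corollary}\label{cor:SW}
Let $W$ have spectrum in the disc of radius $R$, and suppose that $W$ is regular or positive. Then
\[
2R^2+u_W(x+3R^2t,\,y,\,t)
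\]
is a limit of positive solitons on $[-2R,2R]$, with all derivatives and uniformly on compact sets. In particular, $-2R^2\le u_W\le6R^2$ on $\R^3$.
\end{corollary}

\begin{proof}
By scaling we may assume $R=1$. Call the variable of $W$ now $\zeta$. By Propositions \ref{prop:regpos} and \ref{prop:approx}, $W$ is a soliton limit with respect to $z=\zeta+\zeta^{-1}$. We must compare the solutions given by the two variables. Write
\[
xz+yz^2+tz^3=2y+\sum_{j=1}^3t_j'(\zeta^j+\zeta^{-j}),\qquad (t_1',t_2',t_3')=(x+3t,\,y,\,t).
\]
Let $\psi$ be the series of Theorem \ref{thm:Sato}(2) for $\zeta$, at the times $t_j'$, and let $\chi_1$ be its first coefficient. Then
\[
e^{2y}\psi=e^{xz+yz^2+tz^3}\big(1+(\chi_1-t_1')z^{-1}+\cdots\big).
\]
By uniqueness, this is the corresponding series for $z$. So the solution for $z$ is $2+u_W(x+3t,y,t)$, near the origin and hence everywhere by analyticity. Now apply Theorem \ref{thm:main}.
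\end{proof}

Let $\Gamma$ be an \emph{M-curve}, that is, a compact Riemann surface of genus $g$ with an antiholomorphic involution fixing $g+1$ ovals. Choose a point $P$ on one oval, a real local parameter $z^{-1}$ at $P$, and a divisor $\mathcal E$ with one point on each of the other ovals. Let $W$ consist of the expansions at $P$ of the real meromorphic functions whose poles away from $P$ are bounded by $\mathcal E$. By \cite{DN}, the real regular finite-gap solutions of the KP equation are the solutions $u_W$ given by such data.

\begin{corollary}\label{cor:gap}
After a Galilean boost, every real regular finite-gap solution of the KP equation is a limit of positive solitons on a fixed interval.
\end{corollary}

\begin{proof}
An element of $W$ of degree $d$ is a real section of $\mathcal O(\mathcal E+dP)$, so it has $g+d$ zeros as a section. It has an odd number of zeros on each oval that meets $\mathcal E$. Hence $d\ge0$, and at most $d$ zeros lie off these $g$ ovals. By the Riemann-Roch theorem, $W$ is a plane. Take $R$ so large that $|z|\ge R$ is a coordinate disc about $P$ which avoids the other ovals. Then $W$ has spectrum in $|z|\le R$ by \cite[Section 6]{SW}, and we have just seen that it is positive. Apply Corollary \ref{cor:SW}.
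\end{proof}

\subsection{The doubly infinite f-KT hierarchy}
A sequence of planes $W_k$, $k\in\mathbb Z$, with $zW_{k+1}\subset W_k$ determines a solution of the f-KT hierarchy for a doubly infinite matrix, with $\tau$-functions $\tau_{W_k}$; see \cite{AvM}. We call the solution \emph{complete} if every $W_k$ is regular. We use the following theorem of Bloch and Karp \cite{BK}: a partial flag with consecutive dimensions, all of whose members are tnn, extends to a point of the tnn complete flag variety.

\begin{theorem}\label{thm:fKT}
Let $(W_k)$ be a complete solution whose planes have spectrum in $I=[-2,2]$, and let $d\ge0$. There is a sequence of f-KT flows on tnn flag varieties, with eigenvalues in $I$, and a sequence of indices $N$, with the following property. For $|k|\le d$, the functions $\tau_{N+k}$ converge to $\tau_{W_k}$ uniformly on compact sets, after multiplication by constants and by gauge factors which do not depend on $k$.
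\end{theorem}

\begin{proof}
Put $\widetilde W_k=(z/\zeta)^kW_k$, so that $\zeta\widetilde W_{k+1}\subset\widetilde W_k$. The function $z/\zeta$ is holomorphic and nonzero on $\widehat\C\setminus I$. By \eqref{eq:two} and Theorem \ref{thm:Sato}(4), $\widetilde W_k$ has spectrum in $I$, and it is positive by Proposition \ref{prop:regpos}. A common dilation preserves the inclusions, so we may assume \eqref{eq:decay} for $|k|\le d$.

Carry out the construction of Section \ref{sec:closure} for $\widetilde W_k$, with $N+k$ in place of $N$. Since $\zeta^{N+k+1}\widetilde W_{k+1}\subset\zeta^{N+k}\widetilde W_k$, the closed images of the maps $\Phi$ decrease with $k$. Hence the spans of the functions $f_r$ increase with $k$. Evaluating them at the same $n$ points gives nested tnn subspaces of dimensions $N-d,\dots,N+d$. By \cite{BK} they belong to a tnn complete flag, which defines an f-KT flow.

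Let $U_{N+k}$ be the plane of its $\tau$-function $\tau_{N+k}$. Letting first $n$ and then $N$ tend to infinity, we have $(z/\zeta)^{N+k}U_{N+k}\to\widetilde W_k$. That is, $(z/\zeta)^NU_{N+k}\to W_k$, with a gauge independent of $k$. The linear terms of the $\tau$-functions therefore converge, and the normalized $\tau$-functions converge uniformly on compact sets by Corollary \ref{cor:compact}.
\end{proof}

\begin{remark}
Our proof of Proposition \ref{prop:regpos} uses all the times. For solitons, regularity in $x,y,t$ alone already forces total non-negativity \cite{KW13}. We do not know whether this remains true for every plane with bounded spectrum.
\end{remark}

\begin{thebibliography}{GKZ92}

\bibitem[AG18]{AG} S.~Abenda and P.~G. Grinevich, \emph{Rational degenerations of M-curves, totally positive Grassmannians and KP2-solitons}, Comm. Math. Phys. \textbf{361} (2018), 1029--1081.

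\bibitem[AvM99]{AvM} M.~Adler and P.~van Moerbeke, \emph{Vertex operator solutions to the discrete KP-hierarchy}, Comm. Math. Phys. \textbf{203} (1999), 185--210.

\bibitem[BK23]{BK} A.~M. Bloch and S.~N. Karp, \emph{On two notions of total positivity for partial flag varieties}, Adv. Math. \textbf{414} (2023), 108855.

\bibitem[DN89]{DN} B.~A. Dubrovin and S.~M. Natanzon, \emph{Real theta-function solutions of the Kadomtsev-Petviashvili equation}, Math. USSR-Izv. \textbf{32} (1989), 269--288.

\bibitem[El21]{El} G.~A. El, \emph{Soliton gas in integrable dispersive hydrodynamics}, J. Stat. Mech. (2021), 114001.

\bibitem[GK02]{GK} F.~R. Gantmacher and M.~G. Krein, \emph{Oscillation matrices and kernels and small vibrations of mechanical systems}, AMS Chelsea, 2002.

\bibitem[GKZ92]{GKZ} F.~Gesztesy, W.~Karwowski, and Z.~Zhao, \emph{Limits of soliton solutions}, Duke Math. J. \textbf{68} (1992), 101--150.

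\bibitem[HB21]{HB} J.~Harnad and F.~Balogh, \emph{Tau functions and their applications}, Cambridge University Press, 2021.

\bibitem[KS18]{KS} Y.~Kodama and B.~Shipman, \emph{Fifty years of the finite nonperiodic Toda lattice: a geometric and topological viewpoint}, {\tt arXiv:1802.02128}.

\bibitem[KW13]{KW13} Y.~Kodama and L.~Williams, \emph{The Deodhar decomposition of the Grassmannian and the regularity of KP solitons}, Adv. Math. \textbf{244} (2013), 979--1032.

\bibitem[KW14]{KW14} Y.~Kodama and L.~Williams, \emph{KP solitons and total positivity for the Grassmannian}, Invent. Math. \textbf{198} (2014), 637--699.

\bibitem[KW15]{KW15} Y.~Kodama and L.~Williams, \emph{The full Kostant-Toda hierarchy on the positive flag variety}, Comm. Math. Phys. \textbf{335} (2015), 247--283; {\tt arXiv:1308.5011}.

\bibitem[Kot08]{Kotani08} S.~Kotani, \emph{KdV flow on generalized reflectionless potentials}, Zh. Mat. Fiz. Anal. Geom. \textbf{4} (2008), 490--528.

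\bibitem[Kot18]{Kotani18} S.~Kotani, \emph{Construction of KdV flow I. $\tau$-function via Weyl function}, Zh. Mat. Fiz. Anal. Geom. \textbf{14} (2018), 297--335.

\bibitem[Lun85]{Lundina} D.~S. Lundina, \emph{Compactness of the set of reflectionless potentials}, Teor. Funktsii Funktsional. Anal. i Prilozhen. \textbf{44} (1985), 55--66.

\bibitem[Mac95]{Mac} I.~G. Macdonald, \emph{Symmetric functions and Hall polynomials}, second ed., Oxford University Press, 1995.

\bibitem[Mar91]{Marchenko} V.~A. Marchenko, \emph{The Cauchy problem for the KdV equation with non-decreasing initial data}, What is integrability?, Springer, 1991, pp.~273--318.

\bibitem[Pur18]{Purbhoo} K.~Purbhoo, \emph{Total nonnegativity and stable polynomials}, Canad. Math. Bull. \textbf{61} (2018), 836--847.

\bibitem[Sat81]{Sato} M.~Sato, \emph{Soliton equations as dynamical systems on infinite dimensional Grassmann manifolds}, RIMS K\^oky\^uroku \textbf{439} (1981), 30--46.

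\bibitem[SW85]{SW} G.~Segal and G.~Wilson, \emph{Loop groups and equations of KdV type}, Publ. Math. IH\'ES \textbf{61} (1985), 5--65.

\bibitem[Sze75]{Szego} G.~Szeg\H{o}, \emph{Orthogonal polynomials}, fourth ed., Amer. Math. Soc., 1975.

\bibitem[Xie22]{Xie} Y.~Xie, \emph{On the full Kostant-Toda lattice and the flag varieties. I. The singular solutions}, {\tt arXiv:2212.03679}.

\end{thebibliography}

\end{document}
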